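\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}\newcommand{\MM}{\mathcal M}\newcommand{\CC}{\mathcal C}
\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}\newcommand{\bb}{\mathfrak b}
\newcommand{\cc}{\mathfrak c}\newcommand{\s}{\mathfrak s}\newcommand{\Nm}{\mathrm N}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

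\begin{document}
\title{Bounds on $2$-torsion in class groups of number fields,\\ uniformly in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $2$-torsion subgroup of the class group of a number field $K$ has size $O_\epsilon(|\Disc(K)|^{1/4+\epsilon})$, with an implied constant that does not depend on the degree of $K$. This improves the bounds of Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao in every degree at least $3$. It also gives, in a stronger form, the degree-free bound that they suggested. The only recent input is the zero-free half-plane for Dedekind zeta functions.
\end{abstract}

\section{Introduction}

Let $K$ be a number field of degree $n$, and let $h_2(K)$ be the order of the $2$-torsion subgroup of its class group $\Cl(K)$. For fixed $n$ one expects that $h_2(K)=O_{n,\epsilon}(|\Disc(K)|^\epsilon)$. Genus theory proves this for $n=2$, and the size of the whole class group gives the exponent $1/2+\epsilon$ for every $n$.

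Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{B6} were the first to lower the exponent in all degrees. They replaced $1/2$ by $\frac12-\frac1{2n}$, and by $.2784\ldots$ for $n=3,4$. For $n\ge5$, Bonolis \cite{Bon} has since saved a further $\frac1{28n}-\frac3{28n(n-1)}$. The method of Ellenberg and Venkatesh \cite{EV} gives $\frac12-\frac1{4(n-1)}$ on the Riemann hypothesis, and Frei, Sofos and Widmer \cite{FSW} showed that a zero-free half-plane suffices for it. Shankar and Tsimerman \cite{ST} reached $1/4$ in each fixed degree, assuming standard conjectures on $L$-functions of elliptic curves.

In all of these results the implied constant depends on $n$. This dependence is serious when $n$ is comparable to $\log|\Disc(K)|$, as it is in a class field tower. Guided by the function field case, the authors of \cite[\S7]{B6} suggested that the square root of the discriminant should bound $h_2(K)$ whatever the degree. We show that essentially the fourth root does.

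\begin{theorem}\label{main}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that every number field $K$, of any degree $n$, satisfies
\[
h_2(K)\le C_\epsilon\, e^{-n/5}\,|\Disc(K)|^{1/4+\epsilon}.
\]
\end{theorem}

In particular, for each $R$, all but finitely many number fields of root discriminant at most $R$ satisfy $h_2(K)\le|\Disc(K)|^{1/4}$. There are unramified towers in which the $2$-rank of the class group grows linearly with the degree \cite{Haj}, so a degree-free bound must have a positive exponent. We do not determine the best such exponent, and we do not prove the conjecture in fixed degree.

Apart from classical results, the proof rests on the following theorem, which at present is available in preprint form. Liu proved it by extending the quasi-Riemann hypothesis of OpenAI \cite{OAI} to all number fields; see also \cite{CW}.

\begin{theorem}[{\cite[Theorem 17.1]{Liu}}]\label{qrh}
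There is an absolute constant $\beta<1$ such that the Dedekind zeta function of every number field has no zero with real part greater than $\beta$.
\end{theorem}

We use it only to supply prime ideals of small norm (Lemma~\ref{primes}), and the value of $\beta$ is irrelevant.

The cubic case of Theorem~\ref{main} lowers the exponents $.2784\ldots$, $.1117\ldots$ and $.7784\ldots$ in the applications given in \cite{B6}.

\begin{corollary}\label{apps}
Let $E$ be an elliptic curve over $\Q$, given by an integral Weierstrass equation. Then:
\begin{itemize}
\item[\rm(a)] $2^{\rank(E)}\le|\Sel_2(E)|=O_\epsilon(|\Disc(E)|^{1/4+\epsilon})$;
\item[\rm(b)] $E$ has $O_\epsilon(|\Disc(E)|^{.1003\ldots+\epsilon})$ integral points.
\end{itemize}
Moreover, there are $O_\epsilon(X^{3/4+\epsilon})$ quartic $A_4$-fields of discriminant less than $X$.
\end{corollary}

Our proof compares two estimates for one average. Put $g=\frac12\log|\Disc(K)|$. Each Arakelov divisor $B$ of $K$ has a theta function $\vt(B)$, which counts its sections with Gaussian weights \cite{GS}. Let $\MM(K)$ be the mean of $\vt(B)$ over the divisor classes of degree $g$ whose underlying ideal class is a square. These form a proportion $1/h_2(K)$ of all classes of degree $g$, and the square of every small ideal gives a section of one of them. This leads to the first estimate. Here and below, $o(\cdot)$ refers to $g\to\infty$, uniformly in $K$.

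\begin{theorem}\label{lower}
We have $\MM(K)\ge h_2(K)\,e^{0.39n-g/2-o(g)}$.
\end{theorem}

The second estimate says that a square class has, on average, hardly more sections than an arbitrary class.

\begin{theorem}\label{upper}
We have $\MM(K)\le 2^{n/4}e^{o(g)}$.
\end{theorem}

Since $0.39-\frac14\log2>\frac15$ and only finitely many fields have bounded discriminant, these two theorems imply Theorem~\ref{main}.

The proof of Theorem~\ref{upper} runs as follows. Suppose that $\MM(K)$ is large. Multiplying sections by squares of primes shows that the mean of $\vt$ grows at least like $e^{\frac12\deg B}$, and Riemann--Roch then shows that it grows at exactly this rate. As a result, allowing a double pole at a random prime $\p$ of norm $p$ multiplies $\vt(B)$ by about $p$, while allowing a simple pole has almost no effect. The polar parts that occur form an approximate subgroup of $\Z/p^2\Z$ of size about $p$, which surjects approximately onto $\F_p$. This set hardly changes as $B$ performs a random walk, and closed loops of the walk show that it is stable under many multipliers. These would generate an approximate copy of $\F_p$ inside $\Z/p^2\Z$, and no such copy exists.

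Several ingredients are borrowed. The use of small primes against torsion goes back to \cite{EV}. Our inequalities for Gaussian sums come from Regev and Stephens-Davidowitz \cite{RS}. The last step is an easy case of the sum-product phenomenon, in the manner of Bourgain, Katz and Tao \cite{BKT} and Bourgain and Chang \cite{BC}.

Section~2 collects the facts we need about theta functions and primes. Theorem~\ref{lower} is proved in Section~3. Section~4 studies the random walk, and Section~5 completes the proof of Theorem~\ref{upper}. Section~6 deduces Corollary~\ref{apps}.

\section{Theta functions of Arakelov divisors, and primes of small norm}

Assume that $K\ne\Q$. By Minkowski's bound, $n\ll g$. Let $\sigma$ run over the $n$ complex embeddings of $K$. A \emph{divisor} is a pair $B=(\bb,w)$, where $\bb$ is a fractional ideal and $w=(w_\sigma)$ is a real vector with $w_{\bar\sigma}=w_\sigma$. We write the group of divisors additively, and we identify $\bb$ with $(\bb,0)$ and $w$ with $(\OO_K,w)$. We write $B\ge0$ if $\bb$ is integral and all $w_\sigma\ge0$. Put
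\[
\deg B=\log\Nm\bb+\sum_\sigma w_\sigma,\qquad
\|x\|_B^2=\sum_\sigma|\sigma x|^2e^{-2w_\sigma},\qquad
\vt(B)=\sum_{x\in\bb^{-1}}e^{-\pi\|x\|_B^2}.
\]
For $y\in K^\times$ let $\dv y=(y\OO_K,(-\log|\sigma y|)_\sigma)$. Both $\deg B$ and $\vt(B)$ depend only on the class of $B$ modulo such divisors.

Let $\Pic_d$ be the compact set of classes of degree $d$. Let $H$ be the group of classes for which $\bb$ is a square in $\Cl(K)$, and put $H_d=H\cap\Pic_d$. Then $H_0$ has index $h_2(K)$ in $\Pic_0$. We write $\E_{\Pic_d}$ and $\E_{H_d}$ for means with respect to Haar measure, so that $\MM(K)=\E_{H_g}\vt$.

Let $\Omega$ be the different of $K$. It has degree $2g$, and it lies in $H$ by Hecke's theorem \cite[Theorem 176]{Hecke}. Poisson summation gives the Riemann--Roch formula \cite{GS}
\begin{equation}\label{RR}
\vt(B)=e^{\deg B-g}\,\vt(\Omega-B).
\end{equation}
The function $\vt$ is increasing. Applying this also to $\Omega-B$, we get
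\begin{equation}\label{lip}
\vt(B)\le\vt(B')\le e^{\deg B'-\deg B}\,\vt(B)\qquad(B\le B').
\end{equation}

\begin{lemma}\label{basic}
If $\deg B=O(g)$, then $\vt(B)\le e^{O(g)}$ and $\sum_\p(\vt(B-\p)-1)\ll g\,\vt(B)$, the sum being over all prime ideals.
\end{lemma}

\begin{proof}
For the first claim we may assume by \eqref{lip} that $\deg B=0$. Every nonzero $x\in\bb^{-1}$ then has $\|x\|_B^2\ge n$, by the AM--GM inequality. So at most $(2r+1)^n$ vectors have length at most $r\sqrt n$, and $\vt(B)\le\sum_{r\ge0}(2r+3)^ne^{-\pi r^2n}\le e^{O(n)}$.

In the second sum, a nonzero $x\in\bb^{-1}$ is counted once for each prime factor of $x\bb$, and $\log\Nm(x\bb)\le\deg B+\frac12\|x\|_B^2$. Differentiating \eqref{lip} along constant vectors $w$ gives
\[
2\pi\sum_x\|x\|_B^2e^{-\pi\|x\|_B^2}\le n\,\vt(B),
\]
and the claim follows.
\end{proof}

For $t\in K\otimes\R$, put
\[
f_B(t)=\frac1{\vt(B)}\sum_{x\in\bb^{-1}+t}e^{-\pi\|x\|_B^2}.
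\]
This function is even, and $0<f_B\le1$ by Poisson summation. Let $\tau=\frac12\log2$, and let $T$ be the constant vector with entries $\tau$. Thus $\deg T=n\tau$ and $\|x\|_{B-T}^2=2\|x\|_B^2$. The next lemma is essentially contained in \cite{RS}, and we include the short proof.

\begin{lemma}\label{gauss}
For all divisors $B\le B'$ and all $t,t'$, we have:
\begin{itemize}
\item[\rm(a)] $f_B(t+t')\ge f_B(t)^2f_B(t')^2$;
\item[\rm(b)] $f_B(t)\le f_{B'}(t)$;
\item[\rm(c)] $f_{B-T}(t)\le f_B(t)^2$;
\item[\rm(d)] $\vt(B)^2\le\vt(B+T)\,\vt(B-T)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda$ be any discrete subgroup of a Euclidean space. Write $\rho(S)=\sum_{x\in S}e^{-\pi\|x\|^2}$ and $f_\Lambda(t)=\rho(\Lambda+t)/\rho(\Lambda)$. For a coset $c\in\Lambda/2\Lambda$, put $F_c(u)=\rho((c+u)/\sqrt2)$. The substitution $(x,x')\mapsto(x+x',x-x')$ gives
\[
\rho(\Lambda+t)\rho(\Lambda+t')=\sum_cF_c(t+t')F_c(t-t').
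\]
In particular $\sum_cF_c(u)^2=\rho(\Lambda+u)\rho(\Lambda)$. Cauchy--Schwarz now gives
\[
f_\Lambda(t)^2f_\Lambda(t')^2\le f_\Lambda(t+t')f_\Lambda(t-t'),
\]
which implies (a). Also $\rho(\Lambda)^2=\sum_cF_c(0)^2\le F_0(0)\sum_cF_c(0)$, which is (d).

By AM--GM we have $2f_\Lambda(c)f_\Lambda(t)\le f_\Lambda(c+t)+f_\Lambda(c-t)$ for all vectors $c$ and $t$. If $\Lambda'\supset\Lambda$ is a discrete subgroup, of any rank, then summing over $c\in\Lambda'/\Lambda$ gives $f_\Lambda\le f_{\Lambda'}$. Apply this to the diagonal in $\Lambda\times\Lambda$, where the two factors carry positive definite quadratic forms $Q$ and $Q'$. In the obvious notation we get $f_{\Lambda,Q+Q'}\le f_{\Lambda,Q}f_{\Lambda,Q'}$. The case $Q'=Q$ is (c). In general it shows, with continuity, that $f$ can only decrease when the form increases. Together with $f_\Lambda\le f_{\Lambda'}$, this proves (b).
\end{proof}

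Let $\PP(P)$ be the set of prime ideals $\p$ that have degree one, are unramified over $\Q$, and satisfy $P/2<\Nm\p\le P$.

\begin{lemma}\label{primes}
There is an absolute constant $A$ such that $|\PP(P)|\gg P/\log P$ for all $P\ge(g+2)^A$.
\end{lemma}

\begin{proof}
Fix a smooth nonzero function $\phi$ supported in $[\frac12,1]$, with $0\le\phi\le1$. The number of nontrivial zeros of $\zeta_K$ with imaginary part in $[t,t+1]$ is $O(g+n\log(|t|+2))$. Hence the explicit formula \cite[Chapter 5]{IK} and Theorem~\ref{qrh} give
\[
\sum_{\p}\sum_{k\ge1}\phi(\Nm\p^k/P)\log\Nm\p=P\int\phi+O(gP^\beta).
\]
Terms with $k\ge2$, or with $\p$ of degree at least $2$, contribute $O(n\sqrt P)$. Ramified primes contribute $O(g)$. All these errors are small compared with the main term once $A$ is large.
\end{proof}

\section{The contribution of square ideals to the mean}

In this section we prove Theorem~\ref{lower}. Fix a small $\epsilon>0$, and let $g$ be large in terms of $\epsilon$. The constants in $O(\epsilon g)$ are absolute. As usual, $K$ has $r_1$ real and $r_2$ complex places.

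A nonzero $x\in\bb^{-1}$ gives a divisor $B+\dv x=(\cc,u)$ with $\cc$ integral, and its term in $\vt(B)$ is $W(u)=\exp(-\pi\sum_\sigma e^{-2u_\sigma})$. By unfolding, there is a constant $c_K>0$ such that, for every measurable $\phi\ge0$,
\begin{align}
\int\phi(v)\,\E_{\Pic_v}(\vt-1)\,dv&=c_K\sum_{\cc}\int\phi(\deg(\cc,u))\,W(u)\,du,\label{unf1}\\
\int\phi(v)\,\E_{H_v}(\vt-1)\,dv&=c_K\,h_2(K)\sum_{\cc\in H}\int\phi(\deg(\cc,u))\,W(u)\,du.\label{unf2}
\end{align}
Here $\cc$ runs over integral ideals, and $du$ is Lebesgue measure on $\R^{r_1+r_2}$. Put
\[
G(s)=\int W(u)e^{-s\deg u}\,du=\Big(\tfrac12\pi^{-s/2}\Gamma(s/2)\Big)^{r_1}\Big(\tfrac12(2\pi)^{-s}\Gamma(s)\Big)^{r_2}.
\]
Take $\phi(v)=e^{-(1+\epsilon)v}$ in \eqref{unf1}. By \eqref{RR} we have $\vt\ge e^{v-g}$ on $\Pic_v$, so the range $g+1\le v\le g+2$ shows that
\begin{equation}\label{cK}
c_K\,\zeta_K(1+\epsilon)\,G(1)\ge e^{-g-O(\epsilon g)}.
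\end{equation}
We bound the right side of \eqref{unf2} from below by choosing $u$, then the small prime factors of $\cc$, and then one large prime factor.

\medskip\noindent\emph{The infinite places.}
Under the probability density $W(u)e^{-\deg u}/G(1)$, the coordinates at different places are independent. So $\deg u$ has variance $O(n)$, and its mean is
\[
m_\infty=-\frac{G'}{G}(1)=\frac n2(\gamma+\log2\pi)+\frac{r_1}2\log2\ \ge\ 1.2\,n,
\]
where $\gamma$ is Euler's constant. By Chebyshev's inequality,
\begin{equation}\label{arch}
\int_{|\deg u-m_\infty|\le\epsilon g}W(u)\,du\ \ge\ \tfrac12G(1)\,e^{m_\infty-\epsilon g}.
\end{equation}

\medskip\noindent\emph{The small primes.}
At most $n$ primes have any given norm. We can therefore choose $z=z(\epsilon)$ so that the primes of norm greater than $z$ contribute at most $\epsilon n$ to $\log\zeta_K(1+\epsilon)$. Form a random ideal $\s$ supported on the primes of norm at most $z$, as follows. The exponents are independent, and a prime of norm $q$ has exponent $k\ge0$ with probability $q(q+1)^{-k-1}$. This exponent has mean $1/q$. So $\log\Nm\s$ and $-\log\Pr(\s)$ have means $m_0$ and $m_0+m_1$ respectively, where
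\[
m_0=\sum_{\Nm\p\le z}\frac{\log\Nm\p}{\Nm\p},\qquad
m_1=\sum_{\Nm\p\le z}\Big(1+\frac1{\Nm\p}\Big)\log\Big(1+\frac1{\Nm\p}\Big).
\]
Both variances are $O_z(n)$. By Chebyshev's inequality, there are at least $\frac12e^{m_0+m_1-\epsilon g}$ such ideals $\s$ with $\log\Nm\s\le m_0+\epsilon g$.

For $0<x\le\frac12$, comparing Taylor series gives $(1+x)\log(1+x)\ge-\log(1-x)-x^3$. Also $\sum_\p\Nm\p^{-3}\le n(\zeta(3)-1)<0.21n$. Hence
\begin{equation}\label{m1}
m_1\ge\log\zeta_K(1+\epsilon)-0.21n-\epsilon n.
\end{equation}

\medskip\noindent\emph{One large prime.}
We use the unconditional discriminant bound of Odlyzko, Serre and Poitou, in the form given by Tsfasman and Vl\u adu\c t \cite[\S3]{TVl}: for fixed $z$,
\[
2\sum_{\Nm\p\le z}\sum_{k\ge1}\frac{\log\Nm\p}{\Nm\p^k+1}+\frac n2(\gamma+\log4\pi)+\frac{r_1}2\ \le\ g+o(g).
\]
(They state it for asymptotically exact families, and every infinite sequence of distinct fields contains one.) Since $\frac1{q+1}+\frac1{q^2+1}\ge\frac1q$, it implies that $2m_0+m_\infty\le g+o(g)$. Therefore
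\[
P:=\exp\big(\tfrac12(g-m_\infty)-m_0+2\epsilon g\big)\ \ge\ e^{\epsilon g}.
\]
By Lemma~\ref{primes}, the ideals $\cc=(\s\p)^2$, with $\s$ as above and $\p\in\PP(P)$, number at least $\exp(m_1+\frac12(g-m_\infty)-O(\epsilon g))$. They all lie in $H$. For each of them, and each $u$ in the range of \eqref{arch}, we have $-g\le\deg(\cc,u)\le g+7\epsilon g$.

Let $\phi$ be the indicator function of this last interval. By \eqref{lip}, the left side of \eqref{unf2} is at most $3g\,e^{7\epsilon g}\MM(K)$. Using \eqref{arch}, and then \eqref{cK} and \eqref{m1}, we obtain
\[
\MM(K)\ge h_2(K)\,c_K\,G(1)\,e^{m_1+(g+m_\infty)/2-O(\epsilon g)}
\ge h_2(K)\,e^{-g/2+m_\infty/2-0.21n-O(\epsilon g)}.
\]
Since $m_\infty\ge1.2n$ and $\epsilon$ is arbitrary, Theorem~\ref{lower} follows. \qed

\section{A large mean forces exact growth along a random walk}

Suppose that Theorem~\ref{upper} is false. Then there are a constant $0<\kappa<1$ and a sequence of fields, with $g\to\infty$, such that $\MM(K)\ge2^{n/4}e^{\kappa g}$. In this section and the next we work along this sequence, and all estimates may depend on $\kappa$.

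By Lemma~\ref{basic}, we can fix $0<\alpha<1$ such that $\vt^{1-\alpha}\le e^{\kappa g/2}$ on $\Pic_g$. Put
\[
P=e^{\kappa g/8},\qquad \PP=\PP(P),\qquad \Delta=n\tau+4\log P,\qquad Z(x)=\E_{H_{g+x}}\vt^\alpha .
\]
Then $|\PP|=P^{1+o(1)}$ and $Z(0)\ge2^{n/4}P^4$. Since $\Omega\in H$, formula \eqref{RR} gives
\begin{equation}\label{Zsym}
Z(x)=e^{\alpha x}Z(-x).
\end{equation}
For $\p\in\PP(Q)$, let $\hat\p$ be the divisor $\p$ plus the constant vector with entries $\frac1n\log(Q/\Nm\p)$. Thus $\hat\p\ge\p$ and $\deg\hat\p=\log Q$. Outside the next proof we always take $Q=P$.

\begin{lemma}\label{linear}
Uniformly for $|x|\le\Delta$, we have $Z(x)=e^{\alpha x/2+o(g)}Z(0)$ and $Z(x)\ge P$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{super}
Z(x')\ge e^{\alpha(x'-x)/2-o(g)}\,(Z(x)-1)\qquad(-\Delta\le x\le x'\le\Delta).
\end{equation}
Put $Q=e^{(x'-x)/2}$. If $Q<(g+2)^A$, then \eqref{super} holds because $Z$ is increasing. Otherwise, for $B\in H_{g+x'}$, Lemma~\ref{basic} gives
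\[
g\,\vt(B)\gg\sum_{\p\in\PP(Q)}\big(\vt(B-2\hat\p)-1\big).
\]
Raise this to the power $\alpha$. By concavity and the inequality $(\vt-1)^\alpha\ge\vt^\alpha-1$, we get
\[
g^\alpha\vt(B)^\alpha\gg|\PP(Q)|^{\alpha-1}\sum_{\p\in\PP(Q)}\big(\vt(B-2\hat\p)^\alpha-1\big).
\]
Translation by $-2\hat\p$ carries $H_{g+x'}$ to $H_{g+x}$. Averaging over $B$ and applying Lemma~\ref{primes} proves \eqref{super}.

Now let $0\le x\le\Delta$. By \eqref{super} and \eqref{Zsym},
\[
Z(-x)\ge e^{-\alpha x/2-o(g)}Z(0)\ge P^{2-o(1)}.
\]
So the term $-1$ in \eqref{super} is negligible on $[-\Delta,\Delta]$, and a second application gives $Z(0)\ge e^{\alpha x/2-o(g)}Z(-x)$. This proves the lemma for $-x$, and \eqref{Zsym} gives it for $x$.
\end{proof}

Put $\lambda(B)=\log\vt(B)-\frac12\deg B$. By \eqref{RR}, $\lambda(\Omega-B)=\lambda(B)$. Let $\mu_x$ be the probability measure on $H_{g+x}$ with density proportional to $e^{\alpha\lambda}$. The map $B\mapsto\Omega-B$ carries $\mu_x$ to $\mu_{-x}$. By Lemma~\ref{linear}, the normalizing constants of the $\mu_x$ agree up to a factor $e^{o(g)}$ for $|x|\le\Delta$. Hence, for $C\in H$ with $|x|,|x+\deg C|\le\Delta$, and for any $\phi\ge0$,
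\begin{equation}\label{change}
\E_{B\sim\mu_x}\big[e^{\alpha(\lambda(B+C)-\lambda(B))}\phi(B+C)\big]=e^{o(g)}\,\E_{\mu_{x+\deg C}}\phi .
\end{equation}

Fix an even integer $N$. Choose independently a class $B_0$ according to $\mu_0$ and primes $\q_1,\dots,\q_N,\p$ uniformly from $\PP$. Define a walk by
\[
B_i=B_{i-1}+(-1)^{i-1}\,2\hat\q_i\qquad(1\le i\le N).
\]
Its degree alternates between $g$ and $g+2\log P$.

\begin{proposition}\label{walk}
There is a quantity $\xi=o(1)$, with $P^\xi\ge2$, such that the following hold with probability $1-o(1)$:
\begin{itemize}
\item[\rm(i)] the primes $\q_1,\dots,\q_N,\p$ are distinct;
\item[\rm(ii)] $\vt(B_0+\p)\le P^\xi\,\vt(B_0)$;
\item[\rm(iii)] $P^{1-\xi}\le\vt(B_i+S+2\p)/\vt(B_i+S)\le P^{1+\xi}$ for $0\le i\le N$ and $S\in\{0,T,-T\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) is clear. Let $\q$ be uniform in $\PP$, and let $|x|\le\Delta$. We have $\E_{\mu_x}(1/\vt)\le1/Z(x)\le1/P$, so Lemma~\ref{basic} gives
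\begin{equation}\label{simple}
\E_{B\sim\mu_x}\E_\q\,\frac{\vt(B-\q)}{\vt(B)}\le\frac1P+O\Big(\frac g{|\PP|}\Big)\le P^{-1+o(1)}.
\end{equation}
By \eqref{RR},
\[
\frac{\vt(B_0+\p)}{\vt(B_0)}=\Nm\p\,\frac{\vt(\Omega-B_0-\p)}{\vt(\Omega-B_0)}.
\]
So (ii) follows from \eqref{simple} and Markov's inequality.

For (iii), call $B_i$ and $B_i+2\hat\p$ the \emph{vertices}, and write $\delta(B)=\lambda(B_0)-\lambda(B)$. We shall show that $\delta(B+S)=o(g)$ with probability $1-o(1)$, for each vertex $B$ and each $S$. All these divisors have degree within $\Delta$ of $g$.

Taking $\phi=1$ in \eqref{change} and applying Markov's inequality, we find that with probability $1-o(1)$,
\begin{equation}\label{oneside}
\delta(B+S)\ge-o(g)\qquad\text{for all vertices $B$ and all $S$}.
\end{equation}
For the opposite bound we claim that, whenever $x$ and $x\pm2\log P$ lie in $[-\Delta,\Delta]$,
\begin{equation}\label{negmom}
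\E_{B\sim\mu_x}\E_\q\,e^{(1-\alpha)(\lambda(B)-\lambda(B\pm2\hat\q))}\le e^{o(g)}.
\end{equation}
By the symmetry $B\mapsto\Omega-B$, it suffices to treat the plus sign. Put $B'=B+2\hat\q$ and $x'=x+2\log P$. By \eqref{change}, the left side of \eqref{negmom} equals
\[
e^{o(g)}\,\E_{B'\sim\mu_{x'}}\E_\q\,e^{\lambda(B'-2\hat\q)-\lambda(B')}
=e^{o(g)}P\;\E_{B'\sim\mu_{x'}}\E_\q\,\frac{\vt(B'-2\hat\q)}{\vt(B')}.
\]
Since $2\hat\q\ge\q$, the claim follows from \eqref{simple}.

Now let $B$ be $B_{i+1}$ or $B_i+2\hat\p$, so that $B$ arises from $B_i$ by one step with a new independent prime. Apply \eqref{change} with $C=B_i-B_0$, and then \eqref{negmom}. This gives
\[
\E\,e^{(1-\alpha)\delta(B)-\delta(B_i)}=\E\big[e^{-\alpha\delta(B_i)}\,e^{(1-\alpha)(\lambda(B_i)-\lambda(B))}\big]\le e^{o(g)}.
\]
So $(1-\alpha)\delta(B)\le\delta(B_i)+o(g)$ with probability $1-o(1)$. Since $\delta(B_0)=0$ and $N$ is fixed, induction gives $\delta(B)\le o(g)$ for every vertex $B$. By Lemma~\ref{gauss}(d),
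\[
\delta(B+T)+\delta(B-T)\le2\delta(B)\le o(g).
\]
With \eqref{oneside}, this shows that $\delta(B+S)=o(g)$ in all cases.

It follows that $\vt(B_i+S+2\hat\p)/\vt(B_i+S)=P^{1+o(1)}$. By \eqref{lip}, replacing $2\hat\p$ by $2\p$ changes this ratio by a factor of at most $4$.
\end{proof}

\section{Polar parts, and an obstruction in $\Z/p^2\Z$}

We now show that Proposition~\ref{walk} is impossible for large $N$. We use two standard inequalities for finite nonempty subsets of an abelian group \cite[Chapters 2 and 6]{TV}. Ruzsa's triangle inequality, for symmetric sets, says that $|E+E''|\,|E'|\le|E+E'|\,|E'+E''|$. Pl\"unnecke's inequality says that if $|E+F|\le L|E|$, then the $k$-fold sumset of $F$ has at most $L^k|E|$ elements.

\subsection{A sum-product lemma}

A bar denotes the image of a subset of $\Z/p^2\Z$ in $\F_p$.

\begin{lemma}\label{sumprod}
Let $p$ be prime, let $E\subset\Z/p^2\Z$ be nonempty and symmetric, and let $Y$ be a set of units with $|\bar Y|>p^{5/6}$. If $|E+yE|\le L|E|$ for all $y\in Y\cup\{1\}$, then $|\bar E|^2\le(7L^2)^8|E|$.
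\end{lemma}

\begin{proof}
For $r\in\F_p^\times$, Cauchy--Schwarz gives $|\sum_{y,y'\in\bar Y}e^{2\pi iryy'/p}|\le\sqrt p\,|\bar Y|$. So each $a\in\F_p$ has at least $|\bar Y|^6/p-p^{3/2}|\bar Y|^3>0$ representations as a sum of three products of two elements of $\bar Y$. Choose a lift $s(a)\in\Z/p^2\Z$ of $a$ that is a sum of three products of two elements of $Y$.

The elements $1+s(a)-s(a+1)$ are divisible by $p$, and their sum over $a\in\F_p$ is $p\ne0$. So one of them, say $z$, is $p$ times a unit. The set $zE$ lies in $p\Z/p^2\Z$ and has $|\bar E|$ elements. Hence $|E+zE|\ge|\bar E|^2$.

On the other hand, the triangle inequality gives $|E+yy'E|\le L^2|E|$ for $y,y'\in Y$. Let $F$ be the union of $E$ and the six sets $yy'E$ for the products occurring in $z$. Then $|E+F|\le7L^2|E|$, and $E+zE$ lies in the $8$-fold sumset of $F$. Pl\"unnecke's inequality completes the proof.
\end{proof}

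\subsection{Closed loops of the walk}

Let $B=(\bb,w)$ have degree $g$. By Minkowski's theorem there is a nonzero $x\in\bb^{-1}$ with $|\sigma x|\le e^{w_\sigma}$ for all $\sigma$. Choose one. Then $B+\dv x=(\cc,u)\ge0$, and we call $(\cc,(\lfloor u_\sigma/\tau\rfloor)_\sigma)$ the \emph{type} of $B$. Since $\Nm\cc\le e^g$ and $\sum u_\sigma\le g$, the number of types is at most
\[
e^{2g}\zeta(2)^n\,2^{g/\tau+n}\le e^{C_1g},
\]
with $C_1$ absolute. Fix an even $N$ with $P^{N-2}\ge e^{C_1g}$.

By Proposition~\ref{walk}, we can fix $B_0$ so that (i)--(iii) hold for a proportion $1-o(1)$ of the pairs $(\omega,\p)$, where $\omega=(\q_1,\dots,\q_N)$. Call these pairs \emph{good}. Represent $B_0$ by a divisor whose ideal is prime to every member of $\PP$, and write $B_\omega$ for the endpoint $B_N$ of the walk.

There are $P^{N+o(1)}$ paths $\omega$. Sort them by the type of $B_\omega$. The types with fewer than $P^{3/2}$ paths account for a proportion $o(1)$ of all paths. So there is a set $\CC$ of at least $P^{3/2}$ paths of a single type such that a proportion $1-o(1)$ of $\CC\times\PP$ is good. Fix $\omega_0\in\CC$ such that $(\omega_0,\p)$ is good for a proportion $1-o(1)$ of the primes $\p$. By the definition of type, each $\omega\in\CC$ has an element $y_\omega\in K^\times$ with
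\begin{equation}\label{loop}
B_\omega-\dv y_\omega=B_{\omega_0}+w_\omega,\qquad\text{where $w_\omega$ has all entries in $[-\tau,\tau]$.}
\end{equation}
The ideal $y_\omega\OO_K$ is a product of powers of the primes in $\omega$ and $\omega_0$, with exponents $O(1)$. Comparing infinite parts in \eqref{loop} shows that $|\sigma y_\omega|=O(1)$ for all $\sigma$.

\begin{lemma}\label{multipliers}
There is a prime $\p\in\PP$ such that $(\omega_0,\p)$ is good and the $\p$-adic units $y_\omega$, for $\omega\in\CC$ with $(\omega,\p)$ good, occupy at least $P^{1-o(1)}$ residue classes modulo $\p$.
\end{lemma}

\begin{proof}
We count collisions, as in Gallagher's larger sieve. A nonzero difference $y_\omega-y_{\omega'}$ has conjugates $O(1)$ and a denominator of norm $P^{O(1)}$. So its numerator has $O(g)$ prime factors. A given element equals $y_\omega$ for only $O(1)$ paths with distinct entries, because it determines those entries up to order.

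Consider the triples $(\omega,\omega',\p)$ for which $(\omega_0,\p)$, $(\omega,\p)$ and $(\omega',\p)$ are good and $y_\omega\equiv y_{\omega'}\pmod\p$. By the above, their number is $O(g|\CC|^2+|\CC||\PP|)=O(g|\CC|^2)$. So some $\p$ with $(\omega_0,\p)$ good occurs in $O(g|\CC|^2/|\PP|)$ triples and has $(\omega,\p)$ good for at least half of the $\omega\in\CC$. By Cauchy--Schwarz, the corresponding $y_\omega$ occupy $\gg|\PP|/g$ classes.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

Fix $\p$ as in Lemma~\ref{multipliers}, and put $p=\Nm\p$. Since $\p$ is unramified of degree one, $\OO_K/\p^2=\Z/p^2\Z$. The group $M=\p^{-2}/\OO_K$ of polar parts is free of rank one over this ring.

If $B=(\bb,w)$ with $\bb$ prime to $\p$, then localization at $\p$ identifies $\p^{-2}\bb^{-1}/\bb^{-1}$ with $M$. So $f_B$ is a function on $M$, and
\begin{equation}\label{mass}
\sum_{t\in M}f_B(t)=\frac{\vt(B+2\p)}{\vt(B)},\qquad
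\sum_{t\in pM}f_B(t)=\frac{\vt(B+\p)}{\vt(B)}.
\end{equation}
Define the symmetric set
\[
E(B)=\{t\in M: f_B(t)\ge P^{-3\xi}\}.
\]
It increases with $B$, by Lemma~\ref{gauss}(b). If $y$ is a $\p$-adic unit, then $f_{B+\dv y}(t)=f_B(yt)$, and so $E(B-\dv y)=yE(B)$.

Let $B=B_i$ lie on a path $\omega$ with $(\omega,\p)$ good. By Lemma~\ref{gauss}(a), $f_{B+S}\ge P^{-12\xi}$ on $E(B+S)+E(B+S)$. Hence (iii) and \eqref{mass} give
\begin{equation}\label{doubling}
|E(B+S)+E(B+S)|\le P^{1+13\xi}\qquad(S=0,T).
\end{equation}
Next, Lemma~\ref{gauss}(c) and (iii) give
\[
\sum_{t\in M}f_B(t)^2\ge\sum_{t\in M}f_{B-T}(t)\ge P^{1-\xi}.
\]
The elements outside $E(B)$ contribute at most $P^{-3\xi}P^{1+\xi}\le\frac12P^{1-\xi}$ to the left side. Therefore
\begin{equation}\label{large}
|E(B)|\ge\tfrac12P^{1-\xi}.
\end{equation}

For symmetric subsets of $M$, write $E'\sim E''$ if both have at least $P^{1-o(1)}$ elements and $|E'+E''|\le P^{1+o(1)}$. By the triangle inequality, this relation is transitive along chains of bounded length. It is also preserved under multiplication by units.

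Put $E=E(B_0)$. Of any two consecutive sets $E(B_{i-1})$ and $E(B_i)$, one contains the other. So \eqref{doubling} and \eqref{large} show that $E(B_\omega)\sim E$ whenever $(\omega,\p)$ is good. If moreover $\omega\in\CC$, then \eqref{loop} gives
\[
y_\omega E(B_\omega)=E(B_{\omega_0}+w_\omega)\subset E(B_{\omega_0}+T).
\]
The last set also contains $E(B_{\omega_0})$. By \eqref{doubling} with $S=T$, we conclude that
\[
y_\omega E\sim y_\omega E(B_\omega)\sim E(B_{\omega_0})\sim E,
\]
uniformly in $\omega$. Identify $M$ with $\Z/p^2\Z$. By Lemma~\ref{multipliers}, we may apply Lemma~\ref{sumprod} to $E$ and these multipliers, with $L=P^{o(1)}$. It gives $|\bar E|^2\le P^{1+o(1)}$.

However, if two elements of $E$ are congruent modulo $pM$, then their difference is an element of $pM$ at which $f_{B_0}\ge P^{-12\xi}$. By (ii) and \eqref{mass}, there are at most $P^{13\xi}$ such elements. So $|\bar E|\ge P^{-13\xi}|E|\ge P^{1-o(1)}$, a contradiction. This proves Theorem~\ref{upper}, and with it Theorem~\ref{main}. \qed

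\section{Elliptic curves and $A_4$-quartic fields}

We deduce Corollary~\ref{apps} by the reductions of \cite[\S\S5--6]{B6}. Let $K$ be the cubic \'etale algebra of the nonzero $2$-torsion points of $E$, so that $|\Disc(K)|\ll|\Disc(E)|$. Brumer and Kramer \cite[Proposition 7.1]{BK} show that $|\Sel_2(E)|\ll_\epsilon|\Disc(E)|^\epsilon h_2(K)$. Applying Theorem~\ref{main} to the factors of $K$ gives (a).

By Helfgott and Venkatesh \cite[Corollary 3.11]{HV}, the number of integral points on $E$ is $O_\epsilon(|\Disc(E)|^\epsilon e^{(b+\epsilon)\rank(E)})$, where $b=.2782\ldots$. Since $b/(4\log2)=.1003\ldots$, part (b) follows from (a).

Finally, Baily \cite{Baily} bounds the number of $A_4$-quartic fields of discriminant less than $X$ by
\[
O_\epsilon\Big(X^\epsilon\sum_Kh_2(K)\,(X/\Disc(K))^{1/2}\Big),
\]
where $K$ runs over the cyclic cubic fields of discriminant less than $X$. There are $O(Y^{1/2})$ cyclic cubic fields of discriminant less than $Y$. So Theorem~\ref{main} and partial summation give the bound $O_\epsilon(X^{3/4+\epsilon})$. \qed

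\end{document}
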